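\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Spin$^c$--structures and homeomorphisms\\ of complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct arbitrarily large families of minimal surfaces of general type that are pairwise homeomorphic by maps preserving the canonical class, but are pairwise nondiffeomorphic. The surfaces have finite fundamental group, and their universal covers are deformation equivalent. They are distinguished by the bordism class of the canonical spin$^c$--structure. For a large class of 4--manifolds, bordism also tells exactly which spin$^c$--structures with a given Chern class are related by homeomorphisms.
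\end{abstract}

\section{Introduction}

The smooth topology of surfaces of general type has been understood mainly through the canonical class. If $X$ is such a surface, minimal and with $p_g>0$, its Seiberg--Witten invariant is nonzero exactly on the canonical spin$^c$--structure $s_X$ and its conjugate \cite[Theorem 7.4.1]{Mo}. An orientation-preserving diffeomorphism between two of these surfaces therefore preserves the canonical class $K$ up to sign. This explains the standard examples of homeomorphic, nondiffeomorphic surfaces of general type (eg \cite{E,Sa}), whose canonical classes have different divisibilities. Friedman and Morgan \cite{FM} asked whether minimal surfaces of general type can still be told apart when an isometry of their cohomology matches the canonical classes. Catanese \cite{C} proposed simply connected candidates, related by homeomorphisms preserving $K$. The best known candidates have since turned out to be diffeomorphic: see \cite{CW} for the $(a,b,c)$--surfaces and \cite{AK} for the Horikawa surfaces. As far as we know, no nondiffeomorphic pair of this kind has been found, with any fundamental group.

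We show that there are arbitrarily many surfaces with ample canonical bundle and finite fundamental group that are pairwise homeomorphic by maps preserving $K\in H^2(X;\Z)$, but pairwise nondiffeomorphic (Theorem~\ref{main}). The homeomorphisms lift, so they also preserve $K$ on every covering space. The examples depend on 2--torsion in $H^2(X;\Z)$, in whose presence $K$ does not determine $s_X$. Gompf \cite{G} showed that homeomorphisms, and even homotopy equivalences, nevertheless transport spin$^c$--structures canonically. Between our surfaces, no homotopy equivalence takes one canonical spin$^c$--structure to another or to its conjugate. The method says nothing about simply connected surfaces, for which the question remains open.

Our invariant is the class of $(X,s_X)$ in the spin$^c$--bordism of $B\pi_1(X)$. We compute its dependence on the spin$^c$--structure and show that Gompf's correspondence preserves it (Propositions~\ref{change} and~\ref{htpy}). With Kreck's modified surgery \cite{K}, this determines the action of homeomorphisms on spin$^c$--structures under mild hypotheses (Theorem~\ref{action}). Spin$^c$--bordism of 4--manifolds was used earlier, for other purposes, in \cite{B} and \cite{CCPS}. We then find a projective surface $S$ with finite fundamental group on which the invariant detects many 2--torsion line bundles $T$. The examples are the 7--fold cyclic covers of $S$ defined by the bundles $L\otimes T$, for a fixed ample $L$. In degree 7, twisting by $T$ changes neither the homeomorphism type nor $K$, but it moves the canonical spin$^c$--structure by $c_1(T)$ (Proposition~\ref{covers}).

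\section{Spin$^c$--bordism and cyclic covers}

Unless otherwise stated, 4--manifolds are smooth, closed, connected and oriented, and coefficients are integers. We write the action of $H^2(X)$ on spin$^c$--structures so that $c_1(s+u)=c_1(s)+2u$. For an orientation-preserving homotopy equivalence $g$, the correspondence $g^*$ of \cite[Theorem 5]{G} is equivariant for this action and preserves Chern classes and conjugation. For a diffeomorphism it is the usual pullback.

Let $\Omega_*$ denote spin$^c$--bordism. Recall that $\Omega_0=\Z$ and $\Omega_1=\Omega_3=0$, that $\Omega_2=\Z$ is generated by $S^2$ with $c_1=2$, and that $\Omega_4\cong\Z^2$ is detected by the signature $\sigma$ and $c_1^2$. For a connected $CW$--complex $Y$, consider the Atiyah--Hirzebruch spectral sequence for $\Omega_*(Y)$. The only differential that can affect $E_{2,2}=H_2(Y)$ is $d_3\colon H_5(Y)\to H_2(Y)$. Set
$$Q(Y)=H_2(Y)/d_3H_5(Y),\qquad I(Y)=\ker\big(\Omega_4(Y)\to H_4(Y)\big).$$
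We obtain a natural exact sequence
$$0\longrightarrow\Omega_4\longrightarrow I(Y)\overset{\delta}{\longrightarrow}Q(Y)\longrightarrow0.$$
Thus an element of $I(Y)$ vanishes if and only if $\delta$, $\sigma$ and $c_1^2$ vanish on it.

\begin{prop}\label{change}
Let $s$ be a spin$^c$--structure on a 4--manifold $X$, let $u\in H^2(X)$, and let $\varphi\colon X\to Y$ be a map. Then $[X,s+u,\varphi]-[X,s,\varphi]$ lies in $I(Y)$, and $\delta$ takes it to the class of $\varphi_*(u\cap[X])$.
\end{prop}

\begin{proof}
The first assertion is clear. Let $D$ be a closed tubular neighborhood of a connected surface $\Sigma$ dual to $u$. The structures $s+u$ and $s$ are identified over $C=X-\operatorname{int}D$. Take two copies of $X\times[0,1]$ carrying these structures, reverse the second, and glue them along $C\times1$. The resulting bordism shows that the difference is represented by the $S^2$--bundle $D\cup-D$ over $\Sigma$, with a map to $Y$ that factors up to homotopy through $\varphi|\Sigma$.

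The class of this bundle in $Q(\Sigma)=H_2(\Sigma)\otimes\Omega_2$ is $[\Sigma]$ times the class of a fiber. If both halves carried $s$, the fiber would bound. Adding $u$ on the first half increases $c_1$ of the fiber by 2, so the fiber is the generator of $\Omega_2$. Now apply naturality to $\varphi|\Sigma$.
\end{proof}

\begin{prop}\label{htpy}
Let $g\colon X\to X'$ be an orientation-preserving homotopy equivalence of 4--manifolds. For any spin$^c$--structure $s$ on $X'$ and any map $\varphi\colon X'\to Y$, we have $[X,g^*s,\varphi g]=[X',s,\varphi]$ in $\Omega_4(Y)$.
\end{prop}

\begin{proof}
The difference lies in $I(Y)$ and has $\sigma=c_1^2=0$, so it suffices to compute $\delta$. Let $\mathbf B$ be the classifying space for spin$^c$ spherical fibrations constructed in \cite{G}, and let $\mathbf M$ be its Thom spectrum. The map $B\Spin^c\to\mathbf B$ is a $\pi_2$--isomorphism of simply connected spaces, with $\pi_3(B\Spin^c)=0$ and $\pi_3(\mathbf B)=\pi_3(BSG)=\Z_2$. By the Hurewicz and Thom isomorphisms, the cofiber of $M\Spin^c\to\mathbf M$ is 2--connected with $\pi_3=\Z_2$. Since $\Omega_2$ has no torsion, $\Omega_j\to\pi_j(\mathbf M)$ is an isomorphism for $j\le2$. Comparing spectral sequences, we see that $Q(Y)$ injects into the term $E^\infty_{2,2}$ for $\mathbf M_*(Y)$. Hence $\delta$ vanishes on any element of $I(Y)$ that maps to zero in $\mathbf M_4(Y)$.

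The image of a bordism class in $\mathbf M_4(Y)$ is the composite of the collapse map onto the Thom spectrum of the normal bundle with a map from that spectrum to $\mathbf M\wedge Y_+$. The second map depends only on the Spivak fibration, its spin$^c$--structure and the map to $Y$. The correspondence $g^*$ is defined by the canonical equivalence of Spivak fibrations covering $g$, which matches the collapse maps \cite{Sp,W}. Thus our two classes have the same image.
\end{proof}

To construct homeomorphisms we use modified surgery. Let $B\to BO$ be a fibration, where $B$ is a connected complex of finite type and $\pi=\pi_1(B)$ is finite. A $B$--structure on a manifold is a lift of its stable normal bundle to $B$. For a 4--manifold $X$ with $B$--structure, the kernel of $\pi_2(X)\to\pi_2(B)$ carries a quadratic form over $\Z[\pi]$. We need the following theorem of Kreck \cite{K}. In this form it is obtained by combining the strict cancellation theorem stated in \cite[Section 1.2]{CS} with the description of the surgery obstruction in \cite[Section 2.1]{CS}.

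\begin{quote}
$(*)$ {\it Let $X_0,X_1$ be $B$--bordant 4--manifolds with the same Euler characteristic, whose maps to $B$ are 2--connected. If the quadratic form of $X_0$ splits off two hyperbolic planes over $\Z[\pi]$, then there is a $B$--bordism $W$ from $X_0$ to $X_1$ that is an $s$--cobordism.}
\end{quote}

The hypothesis on the form holds if $X_0$ contains a simply connected, codimension 0 submanifold $V$ such that $\pi_2(V)\to\pi_2(B)$ is zero and the intersection form of $V$ contains the sum of two hyperbolic planes. Indeed, equivariant intersection and self-intersection numbers of spheres in $V$ are ordinary integers. The four basis elements therefore span a hyperbolic quadratic form over $\Z[\pi]$, which splits off because it is nonsingular.

Since $\pi$ is finite, $W$ is topologically a product \cite{FQ}. This gives an orientation-preserving homeomorphism $h\colon X_0\to X_1$ that commutes up to homotopy with the maps to $B$. The Spivak fibration of $W$ restricts to those of its ends, and the two collapse maps become homotopic in its Thom space. Consequently, $h^*$ matches the two restrictions of any spin$^c$--structure on $W$.

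\begin{theorem}\label{action}
Let $X$ be a 4--manifold with finite fundamental group $\pi$ and classifying map $\varphi\colon X\to B\pi$, and let $s$ be a spin$^c$--structure such that $c_1(s)\colon\pi_2(X)\to\Z$ is onto. Suppose $c_1(s)$ vanishes on a simply connected, codimension 0 submanifold whose intersection form contains the sum of two hyperbolic planes. For $t\in H^2(X)$ with $2t=0$, the following are equivalent.
\begin{itemize}
\item[(a)] There is an orientation-preserving homeomorphism $h$ of $X$ with $\varphi h\simeq\varphi$ and $h^*(s+t)=s$.
\item[(b)] There is a homotopy equivalence with these properties.
\item[(c)] The class $\varphi_*(t\cap[X])$ vanishes in $Q(B\pi)$.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by Propositions~\ref{change} and~\ref{htpy}. Given (c), Proposition~\ref{change} shows that $[X,s,\varphi]=[X,s+t,\varphi]$, since the two structures have the same Chern class. Both define 2--connected maps to $B=B\pi\times B\Spin^c$, because $c_1$ identifies $\pi_2(B)$ with $\Z$. Now $(*)$ and the subsequent discussion give (a).
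\end{proof}

It is not obvious that condition (c) can fail for a finite group. For an aspherical 4--manifold, however, the corresponding class is nonzero whenever $t$ is. We transfer this to a finite quotient. Let $\beta\colon H^1(\,\cdot\,;\Z_2)\to H^2(\,\cdot\,)$ denote the Bockstein homomorphism.

\begin{prop}\label{group}
There are a finite solvable group $G_1$, a class $a\in H^1(G_1;\Z_2)$, a smooth projective surface $A$ and a map $\psi\colon A\to BG_1$ such that $\tau=\beta a\cap\psi_*[A]$ is nonzero in $Q(BG_1)$.
\end{prop}

\begin{proof}
Let $A$ be the quotient of a product of two elliptic curves by the free involution $(z,w)\mapsto(z+e,-w)$, where $e$ has order 2. Then $A$ is aspherical, $\pi=\pi_1(A)$ contains $\Z^4$ with index 2, and $H_1(A)\cong\Z^2\oplus\Z_2^2$. Choose $a\in H^1(A;\Z_2)$ with $\beta a\ne0$. By Poincar\'e duality $\beta a\cap[A]\neq0$, so some $\omega\in\operatorname{Hom}(H_2(A),\Q/\Z)=H^2(\pi;\Q/\Z)$ is nonzero on this class.

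A finitely generated, virtually abelian group is good in the sense of Serre \cite[I.2.6]{Se2}. Hence inflation gives isomorphisms
$$\varinjlim H^k(G;\Q/\Z)\cong H^k(\pi;\Q/\Z),$$
where $G$ runs over the finite quotients of $\pi$, and likewise for $\Z_2$--coefficients. (Goodness concerns finite coefficients; pass to the limit to get $\Q/\Z$.) Thus $a$ and $\omega$ come from classes on some finite quotient $G_0$, which we denote by the same letters. The homomorphism $\omega\circ d_3\colon H_5(G_0)\to\Q/\Z$ is an element of $H^5(G_0;\Q/\Z)$. Since $H^5(\pi;\Q/\Z)=0$, it inflates to zero on some larger finite quotient $G_1$. By naturality of $d_3$, the inflation of $\omega$ to $G_1$ vanishes on $d_3H_5(G_1)$. It therefore defines a homomorphism $Q(BG_1)\to\Q/\Z$, and this is nonzero on $\tau$.
\end{proof}

A diffeomorphism may induce any automorphism of the fundamental group, and automorphisms could identify the bordism classes that we wish to distinguish. We prevent this by encoding the Cayley graph of the group in an extension, in the spirit of Frucht's theorem.

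\begin{lemma}\label{rigid}
For any finite group $G$ there is a finite group $\Gamma=N\rtimes G$, with $N$ solvable, such that every automorphism of $\Gamma$ preserves $N$ and induces an inner automorphism of $G$.
\end{lemma}

\begin{proof}
Choose a prime $q\ge5$ and, for $k\in G$, distinct primes $p_k\equiv1\pmod q$, none of which divides $|G|$. Fix $\zeta_k\in\mathbb F_{p_k}^\times$ of order $q$. Let $\Lambda$ be the group of functions $v\colon G\to\Z_q$, with $G$ acting by $(gv)(h)=v(g^{-1}h)$. The evaluations $\chi_h(v)=v(h)$ form a basis of its dual. Let $P_k$ be the $\mathbb F_{p_k}$--vector space with basis $\{e_h\}_{h\in G}$. The formulas
$$g\,e_h=e_{gh},\qquad v\,e_h=\zeta_k^{\,v(h)+2v(hk)}e_h$$
define an action of $\Lambda\rtimes G$ on $P_k$. Set $N=(\prod_kP_k)\rtimes\Lambda$ and $\Gamma=N\rtimes G$.

Each $P_k$ is a normal Sylow subgroup of $\Gamma$, and $\Lambda$ is a normal Sylow subgroup of the quotient by their product. An automorphism $\alpha$ of $\Gamma$ therefore preserves $N$ and induces compatible automorphisms of each $P_k$, of $\Lambda$ and of $G$. It follows that $\chi\mapsto\chi\circ\alpha^{-1}$ permutes the weights $\{\chi_h+2\chi_{hk}\}_{h\in G}$ of $\Lambda$ on $P_k$, for each $k$. Taking $k=1$, we find that $\chi_h\circ\alpha^{-1}=\chi_{\rho(h)}$ for some permutation $\rho$ of $G$. The remaining values of $k$ give $\rho(hk)=\rho(h)k$. Thus $\rho$ is left multiplication by some $g_0\in G$, and $\alpha$ acts on $\Lambda$ as $g_0$ does. Since $G$ acts faithfully on $\Lambda$, the automorphism induced on $G$ is conjugation by $g_0$.
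\end{proof}

Next we replace a surface by one with finite fundamental group, retaining its homology class up to sign. The proof combines the Godeaux--Serre construction \cite{Se1} with the classical device of taking a residual intersection.

\begin{prop}\label{residual}
Let $\Gamma$ be a finite group, $A$ a smooth projective surface, possibly disconnected, and $\psi\colon A\to B\Gamma$ a map. There is a connected, smooth projective surface $S$ with $\pi_1(S)=\Gamma$ whose fundamental class maps to $-\psi_*[A]$ in $H_4(\Gamma)$.
\end{prop}

\begin{proof}
Let $\tilde A\to A$ be the $\Gamma$--cover classified by $\psi$. The pullback of a sufficiently ample bundle on $A$ embeds $\tilde A$ equivariantly in $\mathbb P(R)$ for some representation $R$ of $\Gamma$. Add three copies of the regular representation to $R$. Then the set of points of $\mathbb P(R)$ with nontrivial stabilizer has complex codimension at least 3, and it misses $\tilde A$. Let $Z$ be its image in the projective variety $P=\mathbb P(R)/\Gamma$, and write $\dim P=r+2$. Let $\hat P$ be the blowup of $P$ along $A$, with exceptional divisor $E$, and set $U=\hat P-Z$. Then $U$ is smooth with $\pi_1(U)=\Gamma$. Its classifying map restricts on $E$ to the projection $E\to A$ followed by $\psi$.

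Let $H$ be the pullback to $\hat P$ of a very ample divisor on $P$. Choose a multiple $m$ of $|\Gamma|$ for which $mH-E$ is very ample, and let $S$ be the intersection of $r$ general members of this linear system. Since $\dim Z\le r-1$, the surface $S$ lies in $U$ and is smooth. By the Lefschetz theorem for smooth quasiprojective varieties \cite[II.1.2]{GM}, it is connected and $\pi_1(S)=\pi_1(U)$.

The cohomology of $Z$ vanishes above degree $2r-2$, so
$$H_4(U)\cong H^{2r}_c(U)=H^{2r}(\hat P,Z)\cong H^{2r}(\hat P).$$
Under this isomorphism $[S]$ corresponds to $(mH-E)^r$, which is congruent to $(-E)^r$ modulo $m$. The class $(-E)^r$ corresponds to $-(-E|_E)^{r-1}\cap[E]$. Since $-E$ restricts to the hyperplane class on each fiber $\CP^{r-1}$ of $E\to A$, this projects to $-[A]$. The result follows because $m$ annihilates $H_4(\Gamma)$.
\end{proof}

Now let $L$ be a complex line bundle over a closed, smooth manifold $S$, and let $b$ be a section of $L^7$ transverse to zero. The cyclic cover
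$$X=\{z\in L\mid z^7=b\}\overset{f}{\longrightarrow}S$$
is a submanifold of the total space of $L$, with normal bundle $f^*L^7$. Thus, stably,
\begin{equation}\label{tangent}
TX\cong f^*(TS+L-L^7).
\end{equation}
The virtual bundle $L-L^7$ has a natural spin structure, given by the square root $L^{-3}$ of its determinant. This makes $f$ a spin-oriented map of relative dimension 0. Such a map defines a spin cobordism class $\theta(L)\in M\Spin^0(S)$ (cf \cite{Qu}). A generic path of sections shows that $\theta(L)$ is independent of $b$, and transversality shows that it commutes with pullbacks.

\begin{lemma}\label{seven}
If $S$ is a 4--manifold, then $\theta(L)$ depends only on the integer $c_1(L)^2$.
\end{lemma}

\begin{proof}
First consider $\cO(1)$ over $\CP^1$. The group $M\Spin^0(\CP^1)\cong\Omega_2^{\Spin}(S^2)\cong\Z\oplus\Z_2$ is detected by the degree of the map and the Arf invariant of its domain. For $b$ holomorphic, the cover is a smooth plane curve of degree 7. Its spin structure is the square root $\cO(-1)\otimes\cO(3)=\cO(2)$ of its canonical bundle. The Arf invariant is $h^0(\cO(2))=6$ reduced modulo 2 \cite{A}, so it vanishes. Thus $\theta(\cO(1))=7$ over $\CP^1$.

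It follows that over $\CP^2$ we have $\theta(\cO(1))=7+c^*y$, where $c\colon\CP^2\to S^4$ collapses $\CP^1$ and $y\in M\Spin^0(S^4)$. The bundle $L$ is pulled back from $\cO(1)$ by a map $g\colon S\to\CP^2$, so $\theta(L)=7+(cg)^*y$. By Hopf's theorem, $cg$ is determined up to homotopy by its degree, which is $c_1(L)^2$.
\end{proof}

When $S$ is a projective surface, $L$ is very ample and $b$ is holomorphic, $X$ is a smooth projective surface with
\begin{equation}\label{numbers}
K_X=f^*(K_S+6c_1(L)),\qquad \sigma(X)=7\sigma(S)-112\,c_1(L)^2.
\end{equation}
The holomorphic sections with smooth zero locus form a connected space, so varying $b$ changes $X$ and $f$ only by a deformation.

\begin{prop}\label{covers}
Let $S$ be a smooth projective surface with finite fundamental group. Let $T$ be a holomorphic line bundle with $T^2\cong\cO_S$, and set $t=c_1(T)$. Suppose that $L$ and $L\otimes T$ are very ample, and let $f\colon X\to S$ and $f'\colon X'\to S$ be the 7--fold cyclic covers that they define. Then $f$ and $f'$ are $\pi_1$--isomorphisms, and the universal covers of $X$ and $X'$ are deformation equivalent. The surfaces $X$ and $X'$ are smoothly $s$--cobordant, and there is an orientation-preserving homeomorphism $h\colon X\to X'$ with
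$$f'h\simeq f,\qquad h^*K_{X'}=K_X,\qquad h^*s_{X'}=s_X+f^*t.$$
\end{prop}

\begin{proof}
We apply $(*)$ with $B=S\times B\Spin$, mapped to $BO$ by the sum of the stable normal bundle of $S$ and the universal bundle. A $B$--structure is a spin-oriented map to $S$, so the $B$--bordism group in dimension 4 is $M\Spin^0(S)$. Since $t$ is torsion, Lemma~\ref{seven} shows that $X$ and $X'$ are $B$--bordant. Their branch curves have the same genus, so their Euler characteristics agree.

We check that $f$ is 2--connected; the same argument applies to $f'$. The complement of the branch curve $C$ is affine, so $S$ is obtained from a tubular neighborhood of $C$ by attaching handles of index at least 2. Each handle has seven lifts to $X$, and the ramification curve maps homeomorphically to $C$. Up to homotopy, then, $X$ is obtained from $C$ by attaching seven 2--cells along each loop used for $S$, followed by cells of higher dimension. Hence $f$ is a $\pi_1$--isomorphism. Choosing one lift of each 2--cell gives a homotopy section of $f$ over the 2--skeleton of $S$, so $f$ is onto on $\pi_2$. Since $B\Spin$ is 3--connected, the map $X\to B$ is also 2--connected.

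To find the hyperbolic planes we may choose $b$ as we like. Take sections $\xi_0,\xi_1,\xi_2$ of $L$ such that $x=\xi_1/\xi_0$ and $y=\xi_2/\xi_0$ are local coordinates centered at a point where $\xi_0\ne0$. For $b=\xi_1^2\xi_0^5+\xi_2^3\xi_0^4+\varepsilon\xi_0^7$, the cover is given near this point by $z^7=x^2+y^3+\varepsilon$. For small $\varepsilon\ne0$ it contains the Milnor fiber $V$ of the $(2,3,7)$ singularity, and this remains true after a small perturbation of $b$ makes $C$ smooth everywhere. The manifold $V$ is simply connected, and its intersection form is the sum of $-E_8$ and two hyperbolic planes. It maps into a ball in $S$, so $\pi_2(V)\to\pi_2(B)$ is zero.

Thus $(*)$ gives an $s$--cobordism $W$ with a $B$--structure, whose map $F\colon W\to S$ extends $f$ and $f'$. We obtain a homeomorphism $h$ with $f'h\simeq f$. Since $6t=0$, formula \eqref{numbers} shows that $h^*K_{X'}=K_X$.

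It remains to compare the spin$^c$--structures. On any $B$--manifold, the pullback of $s_S$ and the spin orientation combine to give a spin$^c$--structure $s^\sharp$. The spin$^c$--structure of the complex bundle $L-L^7$ is obtained from its spin structure by adding $c_1(L^{-3})$. Since \eqref{tangent} is an isomorphism of complex bundles, we have
$$s_X=s^\sharp-3f^*c_1(L),\qquad s_{X'}=s^\sharp-3f'^*(c_1(L)+t).$$
The structure $s^\sharp-3F^*(c_1(L)+t)$ on $W$ therefore restricts to $s_{X'}$ on $X'$ and to $s_X-3f^*t=s_X+f^*t$ on $X$, as required.

Finally, $T$ becomes trivial on the universal cover of $S$. The universal covers of $X$ and $X'$ are thus cyclic covers of the same surface, defined by two sections of the same bundle, and so they are deformation equivalent.
\end{proof}

\begin{theorem}\label{main}
For every $n\ge1$ there are $2^{n-1}$ smooth complex projective surfaces, with ample canonical bundle and the same finite solvable fundamental group, such that any two of them, $X$ and $X'$, have the following properties.
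\begin{itemize}
\item[(a)] There is an orientation-preserving homeomorphism $h\colon X\to X'$ with $h^*K_{X'}=K_X$ in $H^2(X;\Z)$.
\item[(b)] The surfaces are smoothly $s$--cobordant, and their universal covers are deformation equivalent.
\item[(c)] No orientation-preserving homotopy equivalence pulls $s_{X'}$ back to $s_X$ or to its conjugate.
\item[(d)] The surfaces are not diffeomorphic.
\end{itemize}
\end{theorem}

\begin{proof}
Take $G_1$, $a$, $A$, $\psi$ and $\tau$ from Proposition~\ref{group}. Let $G=G_1^n$, and let $\Gamma=N\rtimes G$ be given by Lemma~\ref{rigid}. Write $a_i\in H^1(G;\Z_2)$ for the pullback of $a$ from the $i$th factor, and $\psi_i\colon A\to BG$ for $\psi$ followed by the inclusion of that factor. Apply Proposition~\ref{residual} to $n$ disjoint copies of $A$, mapped to $B\Gamma$ by the $\psi_i$ and the inclusion $G\subset\Gamma$. We obtain a surface $S$ with $\pi_1(S)=\Gamma$ such that the composite $\varphi\colon S\to B\Gamma\to BG$ satisfies
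$$\varphi_*[S]=-\sum_i(\psi_i)_*[A].$$

For $\epsilon\in\Z_2^n$, set $a_\epsilon=\sum\epsilon_ia_i$. Let $T_\epsilon$ be the flat line bundle on $S$ with holonomy $\pm1$ given by $\varphi^*a_\epsilon$, so that $c_1(T_\epsilon)=\varphi^*\beta a_\epsilon$. Choose $L$ so ample that every $L\otimes T_\epsilon$ is very ample, $K_S+6c_1(L)$ is ample, and the signature in \eqref{numbers} is negative. Let $f_\epsilon\colon X_\epsilon\to S$ be the 7--fold cyclic cover defined by $L\otimes T_\epsilon$, and let $s_\epsilon$ be its canonical spin$^c$--structure. These $2^n$ surfaces have ample canonical bundle. By Proposition~\ref{covers}, they have fundamental group $\Gamma$, and any two satisfy (a) and (b).

Consider the classes $x_\epsilon=[X_\epsilon,s_\epsilon,\varphi f_\epsilon]\in\Omega_4(BG)$. Propositions~\ref{covers} and~\ref{htpy} give
$$x_\epsilon=[X_0,\ s_0+f_0^*\varphi^*\beta a_\epsilon,\ \varphi f_0].$$
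Since $f_0$ has degree 7 and $2\beta a_\epsilon=0$, Proposition~\ref{change} yields
$$\delta(x_\epsilon-x_0)=\beta a_\epsilon\cap7\varphi_*[S]=\sum_i\beta a_\epsilon\cap(\psi_i)_*[A].$$
The $i$th summand is the image of $\epsilon_i\tau$ under the inclusion of the $i$th factor. Projection onto that factor therefore takes $\delta(x_\epsilon-x_0)$ to $\epsilon_i\tau\in Q(BG_1)$. As $\tau\ne0$, the $2^n$ classes $x_\epsilon$ are distinct. Conjugation of spin$^c$--structures is an involution of $\Omega_4(BG)$, so we can select $2^{n-1}$ of these classes, no two of which are conjugate. We keep the corresponding surfaces.

Suppose $g\colon X_\epsilon\to X_\eta$ is an orientation-preserving homotopy equivalence between two of them, with $g^*s_\eta$ equal to $s_\epsilon$ or its conjugate. By Lemma~\ref{rigid}, the automorphism of $\Gamma$ induced by $g$ descends to an inner automorphism of $G$. Hence $\varphi f_\eta g\simeq\varphi f_\epsilon$. Proposition~\ref{htpy} then shows that $x_\eta$ equals $x_\epsilon$ or its conjugate, so $\eta=\epsilon$. This proves (c).

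Our surfaces have the same nonzero signature, so a diffeomorphism between two of them would preserve orientation. They are minimal of general type, and $b_+>1$ because each is deformation equivalent to a surface containing the Milnor fiber $V$. Their Seiberg--Witten invariants are therefore nonzero exactly on the canonical spin$^c$--structure and its conjugate \cite[Theorem 7.4.1]{Mo}. A diffeomorphism would preserve this pair of structures, so (d) follows from (c).
\end{proof}

\medskip\noindent{\bf Remarks}\quad
(a) Passing to universal covers gives a single simply connected smooth 4--manifold with $2^{n-1}$ free actions of $\Gamma$. Each action is holomorphic for a complex structure of general type, and these complex structures lie in one deformation class. The actions are topologically conjugate, but no two are smoothly conjugate, even after an automorphism of $\Gamma$.

\smallskip
(b) The degree 7 is the smallest for which the construction works. For a cyclic cover of odd degree $d$, twisting by $T$ moves the canonical spin$^c$--structure by $\frac{d-1}2\,t$ relative to $s^\sharp$, so we need $d\equiv3\pmod4$. The Arf invariant in Lemma~\ref{seven} becomes $(d^2-1)/8$ modulo 2, so we also need $d\equiv\pm1\pmod8$.

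\smallskip
(c) If $H_2(\pi)=0$, for example if $\pi$ is cyclic, then condition (c) of Theorem~\ref{action} always holds. Suppose $X$ is a minimal surface of general type with cyclic fundamental group of even order, and that $s_X$ satisfies the hypotheses of that theorem. Then $X$ has a self-homeomorphism that fixes $K_X$ and moves $s_X$ by the class of order 2. It does not preserve the Seiberg--Witten invariant, so it is not homotopic to a diffeomorphism.

\smallskip
(d) The group $G_1$ comes from a limiting argument, and Lemma~\ref{rigid} enlarges it considerably. We have not determined the smallest fundamental group for which a pair as in Theorem~\ref{main} exists. Nor do we know whether minimal surfaces of general type can be nondiffeomorphic when a homeomorphism matches their canonical spin$^c$--structures. For simply connected surfaces, that is the question of \cite{FM} and \cite{C}.

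\end{document}
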